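\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\load}{\mathrm{load}}

\title{A Subquadratic Algorithm for Planar Feedback Arc Set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the \emph{minimum-weight feedback arc set} problem in planar digraphs, a classical application of the Lucchesi--Younger theorem.

We give a deterministic algorithm that takes $O(n^{3/2}\log n)$ time on $n$-vertex digraphs with arbitrary nonnegative real weights. The best earlier bounds known to us are both due to Gabow: $O(n^3)$ for real weights [Journal of Algorithms 1995], and $O(n^{5/2}\log(nN))$ for integer weights up to $N$ [FOCS 1993].

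The algorithm treats the problem as a semi-matching of edges to faces, subject to a matroid constraint on the loads. The residual graph of this problem may have quadratically many arcs. We search it in $O(n\log n)$ time without constructing it, and we use this search in a divide-and-conquer algorithm. Analogous bounds follow for \emph{minimum-weight dijoins} and \emph{minimum-cost strongly connected orientations} of planar graphs.
\end{abstract}

\section{Introduction}

This paper is about making a planar digraph acyclic at minimum cost. The task is NP-hard in general digraphs~\cite{Karp}. In planar digraphs it has been known to be polynomial since the 1970s, but the algorithms are much slower than those for planar flows and matchings.

One may think of the vertices as items to be ranked. An arc $uv$ is a request to place $u$ before $v$, and its weight is the penalty for ignoring the request. If the requests form a directed cycle, some of them must be ignored. We want the ranking with the smallest total penalty.

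Formally, let $D$ be a planar digraph with $n$ vertices and nonnegative arc weights $w$. A \emph{feedback arc set} is a set $J$ of arcs such that $D-J$ is acyclic, and the goal is to minimize $w(J)$. Loops belong to every solution, and parallel arcs can be merged by adding their weights. We therefore assume that $D$ has neither, so it has $O(n)$ arcs. Antiparallel arcs are allowed. Adding, subtracting or comparing two weights takes unit time.

\paragraph{Related works}
A \emph{dijoin} is a set of arcs that meets every directed cut. Under planar duality, feedback arc sets become dijoins. Lucchesi and Younger~\cite{LY} proved a min-max theorem for dijoins, and polynomial algorithms were given by Lucchesi~\cite{Lucchesi}, Karzanov~\cite{Karzanov} and Frank~\cite{FrankDijoin}. Frank and Tardos~\cite{FrankTardos} reduced the problem to weighted matroid intersection.

Gabow~\cite{Gabow95} lowered the running time to $O(n^2m)$ for digraphs with $m$ arcs, which gives $O(n^3)$ for planar feedback arc set. Shepherd and Vetta~\cite{SV} obtained the same bound in a different way. By cost scaling, Gabow~\cite{Gabow93} also solved the planar problem in $O(n^{5/2}\log(nN))$ time for integer weights up to $N$. We know of no later improvement. In particular, as far as we know, it has been open whether subquadratic time is possible, even for unit weights. By comparison, Lipton and Tarjan~\cite{LT} solved weighted planar matching in $O(n^{3/2}\log n)$ time in 1980.

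Much faster algorithms were found recently for several neighboring problems. These include directed global minimum cut~\cite{FLSW}, the cut hierarchy~\cite{CS}, and minimum-cost packings of arborescences~\cite{Zhou,Packing}. Those problems concern spanning trees, or connectivity from a root. A dijoin has to provide connectivity to and from a root at once, and we do not know how to derive a bound for it from these results.

\paragraph{Applications}
Feedback arc sets are used to aggregate inconsistent rankings, to break cyclic dependencies, and to prepare a digraph for layered drawing. The dual problem asks for the cheapest set of one-way streets to open in both directions so that a road network becomes strongly connected.

\subsection*{Our results and techniques}

\begin{theorem}\label{thm:main}
A minimum-weight feedback arc set of an $n$-vertex planar digraph can be found deterministically in $O(n^{3/2}\log n)$ time.
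\end{theorem}

Our algorithm resembles the semi-matching algorithms of Fakcharoenphol, Laekhanukit and Nanongkai~\cite{FLN}. Their weighted algorithm runs Dijkstra's algorithm on a large auxiliary graph without building it, because the edges of that graph fall into structured groups that can be relaxed together. Their unweighted algorithm splits the residual graph along a cut that is crossed in only one direction, and treats the two sides separately. We use the first idea, and our recursion splits along a similar cut. Their groups come from linear cost functions. Ours come from a matroid, and finding them is the main work here.

\begin{itemize}
\item \textbf{Reduction to semi-matching} (Section~\ref{sec:reduction}). We triangulate the graph and regard edges as jobs and faces as machines. An orientation assigns every edge to the face on its right. It is acyclic exactly when all loads are $1$ or $2$ and the faces of load $2$ are independent in a count matroid~\cite{Whiteley}. Euler's formula has been used in a related way for bipolar orientations and upward drawings~\cite{FOR,BDLM}.

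\item \textbf{Searching the residual graph} (Section~\ref{sec:search}). We describe all fundamental circuits of this matroid by paths in two trees, obtained from a low-high order~\cite{GT}. Relaxing these paths as groups, we update an optimal solution after a change to one edge in $O(n\log n)$ time. Tree paths play a similar role for graphic matroids~\cite{GS}, and compact representations of tight sets are central to~\cite{Gabow95}. The update itself is the usual primal-dual step for matroid intersection~\cite{FrankMI}.

\item \textbf{Divide-and-conquer} (Section~\ref{sec:dc}). We temporarily orient a short separating cycle so that the residual graph crosses it in only one direction. We solve the two sides and then free the $O(\sqrt n)$ edges of the cycle one at a time. The pattern of the recursion is that of Lipton and Tarjan~\cite{LT}.

\item \textbf{Dijoins and strong orientations} (Section~\ref{sec:ext}). Duality carries the bound over to these two problems in planar graphs.
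\end{itemize}

We do not reach near-linear time, and we do not improve the bounds for dijoins in non-planar digraphs. The facts (M1)--(M4) about matroids, and the two other main results that we quote, are stated in Appendix~\ref{app}.

\section{Feedback arc sets as semi-matchings}\label{sec:reduction}

In this section we restate the problem in terms of loads on faces and give a certificate of optimality.

\subsection{Reduction}

A \emph{triangulation} is a simple graph $G=(V,E)$ with $n\ge4$ vertices, drawn on the sphere so that all faces are triangles. Let $F$ be its set of faces. Then $|E|=3n-6$ and $|F|=2n-4$. We identify a face with its three vertices. For $X\subseteq F$, let $V(X)$ be the set of vertices of the faces in $X$.

Given $D$, we extend its underlying simple graph to a triangulation $G$. This takes linear time by standard methods. The cost of orienting an edge from $u$ to $v$ is $w(vu)$ if $vu$ is an arc of $D$, and is zero otherwise.

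The arcs of $D$ that disagree with an acyclic orientation of $G$ form a feedback arc set, and its weight is the cost of the orientation. Conversely, if $J$ is a feedback arc set, a topological order of $D-J$ gives an acyclic orientation of cost at most $w(J)$. Theorem~\ref{thm:main} therefore follows from the next theorem.

\begin{theorem}\label{thm:orient}
Given a triangulation with a real cost for each direction of each edge, a minimum-cost acyclic orientation can be found in $O(n^{3/2}\log n)$ time.
\end{theorem}

We say that an oriented edge is \emph{assigned} to the face on its right. Orientations are then the same as assignments of each edge to one of its two faces. These are the semi-matchings of the edge--face incidence graph. Let $c(e,f)$ be the cost of assigning $e$ to $f$, and let $\load(f)$ be the number of edges assigned to $f$. A face is \emph{light} if its load is $1$ and \emph{heavy} if its load is $2$.

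Call a set $I\subseteq F$ \emph{independent} if
\begin{equation}\label{eq:count}
|X|\le |V(X)|-2\qquad\text{for every nonempty }X\subseteq I.
\end{equation}
The right-hand side is nondecreasing and submodular in $X$, so this defines a matroid by (M1). Its rank is at most $n-2$.

\begin{observation}\label{obs:disk}
Suppose that every face is light or heavy. Let $F'$ be the set of faces on one side of a cycle $C$, and let $n'=|V(F')|$. If exactly $j$ edges of $C$ are assigned to faces outside $F'$, then $F'$ contains exactly $n'-1-j$ heavy faces.
\end{observation}
\begin{proof}
By Euler's formula, the closed disk formed by $F'$ has $n'+|F'|-1$ edges. All but $j$ of them are assigned to $F'$, and no other edge is. Subtracting $|F'|$ from the total load gives the number of heavy faces.
\end{proof}

\begin{lemma}\label{lem:acyclic}
An orientation of $G$ is acyclic if and only if every face is light or heavy and the set $B$ of heavy faces is independent. In this case $|B|=n-2$, so $B$ is a base.
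\end{lemma}
\begin{proof}
If all loads are $1$ or $2$, then $|B|=|E|-|F|=n-2$.

For the ``if'' part, suppose that there is a directed cycle. Apply Observation~\ref{obs:disk} to its right side, with $j=0$. We get $n'-1$ heavy faces on at most $n'$ vertices, contrary to \eqref{eq:count}.

For the ``only if'' part, take an acyclic orientation. No triangle is directed, so all loads are $1$ or $2$. Let $X\subseteq B$ be nonempty, and let $G_X$ be the plane subgraph formed by the boundaries of the faces in $X$. The faces of $G_X$ are the members of $X$ and some number $b\ge 0$ of other regions. Let $\lambda$ be the number of edges of $G_X$ that have one of these other regions on their right. Then $G_X$ has $2|X|+\lambda$ edges, and Euler's formula gives
\[
|V(X)|-(2|X|+\lambda)+(|X|+b)\ge2 .
\]
Each of the $b$ regions lies to the right of at least one edge, since otherwise a boundary walk of that region would be a closed directed walk. Hence $\lambda\ge b$, and $|V(X)|-|X|\ge2$.
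\end{proof}

\subsection{Optimality characterization}

During the algorithm, a set $\Phi\subseteq E$ of edges is \emph{fixed} and the remaining edges are \emph{free}.

\begin{definition}
Let $O$ be an acyclic orientation with set $B$ of heavy faces. The \emph{residual graph} $R$ has node set $F$ and two kinds of arcs.
\begin{itemize}
\item A free edge $e$ that is assigned to $f$, and whose other face is $g$, gives a \emph{flip arc} $f\to g$ of length $c(e,g)-c(e,f)$.
\item A light face $g$ and a heavy face $f$ such that $B+g-f$ is a base give an \emph{exchange arc} $g\to f$ of length $0$.
\end{itemize}
For $\pi:F\to\mathbb R$, the \emph{reduced length} of an arc $x\to y$ is its length plus $\pi(x)-\pi(y)$. We call $\pi$ a \emph{certificate} for $(O,\Phi)$ if all reduced lengths are nonnegative.
\end{definition}

By (M3), the exchange arcs have nonnegative reduced lengths if and only if $B$ is a base of minimum $\pi$-weight.

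\begin{lemma}\label{lem:cert}
If $(O,\emptyset)$ has a certificate, then $O$ is a minimum-cost acyclic orientation.
\end{lemma}
\begin{proof}
Let $\pi$ be the certificate. Consider any acyclic orientation $O'$. Let $f'_e$ be the face to which it assigns $e$, and let $B'$ be its set of heavy faces. Then
\[
\cost(O')=\sum_{e\in E}\bigl(c(e,f'_e)-\pi(f'_e)\bigr)+\pi(F)+\pi(B').
\]
The flip arcs show that $O$ minimizes each term of the sum. The exchange arcs show that $O$ minimizes the last term.
\end{proof}

\section{Searching the residual graph}\label{sec:search}

In this section we show how to maintain a certificate in $O(n\log n)$ time when one fixed edge is freed or reversed.

\subsection*{Overview}

Each update is one run of Dijkstra's algorithm on $R$. There are only $O(n)$ flip arcs. The bottleneck is the set of exchange arcs, since a single light face may have $\Omega(n)$ of them.

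We first order the vertices so that each heavy face has its own middle vertex. Joining each middle vertex to the smallest and to the largest vertex of its face gives two trees. We then show that all exchange arcs are generated by a few rules, each of which refers to a path in one of these trees. Finally, we relax each such path as $O(\log n)$ groups. Throughout the section, $O$ is an acyclic orientation and $B$ is its set of heavy faces.

\subsection{Ordering the vertices}

\begin{proposition}\label{prop:order}
In $O(n)$ time we can find a linear order $<$ on $V$, with smallest vertex $s$ and largest vertex $t$, and a bijection $v\mapsto f_v$ from $V\setminus\{s,t\}$ to $B$, such that
\[
f_v=\{p(v),\,v,\,q(v)\}\qquad\text{with}\qquad p(v)<v<q(v).
\]
\end{proposition}
\begin{proof}
We construct the bijection first. Direct the dual of each edge from its left face to its right face. Since $O$ is acyclic, this dual digraph is strongly connected. Take a spanning out-arborescence of it, rooted at any face $f_0$. The edges whose duals are not in the arborescence form a spanning tree of $G$.

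Each face $f\ne f_0$ is assigned $\load(f)-1$ edges of this tree, and $f_0$ is assigned $\load(f_0)$ of them. Delete one tree edge assigned to $f_0$. In the resulting forest, each heavy face is assigned exactly one edge and each light face is assigned none. Root its two trees at arbitrary vertices $s$ and $t$. For $v\notin\{s,t\}$, let $f_v$ be the face to which the parent edge of $v$ is assigned. This is a bijection onto $B$, and $v\in f_v$.

Next, form a digraph on $V$ and a new root $r$. It has the arcs $rs$ and $rt$. For each $v\notin\{s,t\}$, it has arcs into $v$ from the other two vertices of $f_v$. Delete any one vertex $x\in V$, and let $Y$ be the set of remaining vertices that are not reachable from $r$. Then $s,t\notin Y$, and all in-neighbors of vertices of $Y$ lie in $Y+x$. The $|Y|$ heavy faces $f_v$ with $v\in Y$ thus have at most $|Y|+1$ vertices. By \eqref{eq:count}, $Y$ is empty.

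So Theorem~\ref{thm:lowhigh} applies. It gives an order on $V$ in which every $v\notin\{s,t\}$ lies between its two in-neighbors. The extreme vertices of this order must be $s$ and $t$, and we name them so that $s<t$.
\end{proof}

The edges $vp(v)$ form a tree $T^-$ on $V-t$, rooted at $s$. The edges $vq(v)$ form a tree $T^+$ on $V-s$, rooted at $t$. The \emph{apex} of a path in either tree is its vertex nearest to the root. It is the smallest vertex of a path in $T^-$, and the largest vertex of a path in $T^+$.

\subsection{Properties of the exchange arcs}

We define an auxiliary digraph $A$. Its nodes are the faces, a node $e^-$ for every edge $e$ not incident with $t$, and a node $e^+$ for every edge $e$ not incident with $s$. Heavy faces have no outgoing arcs. A light face $\{a<b<c\}$ has arcs to $(ab)^-$ and $(bc)^+$.

Let $e=uw$ with $u<w$. To define the arcs leaving $e^-$, let $P$ be the $u$--$w$ path in $T^-$ and let $z$ be its apex. The node $e^-$ has arcs to
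\begin{enumerate}
\item[(i)] $f_v$, for every $v\in P-z$;
\item[(ii)] $(v\,p(v))^+$, for every $v\in P-z$ with $p(v)\ne z$;
\item[(iii)] $e^+$, if $z\ne u$.
\end{enumerate}
The nodes in (ii) and (iii) exist, because the ends of their edges lie in $P-z$ and so differ from $s$.

The arcs leaving $e^+$ are symmetric. Let $P$ be the $u$--$w$ path in $T^+$, with apex $z$. Then $e^+$ has arcs to $f_v$ for every $v\in P-z$, to $(v\,q(v))^-$ for every $v\in P-z$ with $q(v)\ne z$, and to $e^-$ if $z\ne w$.

\begin{proposition}\label{prop:exchange}
Let $g$ be light and $f$ be heavy. Then $g\to f$ is an exchange arc if and only if $f$ is reachable from $g$ in $A$.
\end{proposition}
\begin{proof}
Let $g=\{a<b<c\}$, and let $Y$ be the set of vertices $v$ such that $f_v$ is reachable from $g$. Below, ``reachable'' always means reachable from $g$ in $A$. We prove one claim for each direction.

\begin{claim}\label{cl:sound}
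If $y\in Y$, then $B+g-f_y$ is independent.
\end{claim}
\begin{proof}
Suppose not. Since $B$ is independent, some set violating \eqref{eq:count} has the form $X+g$ with $X\subseteq B-f_y$. Put $W=V(X+g)$, so that $|X|\ge|W|-2$. Let $W^\circ$ be $W$ without its smallest and largest vertices.

If $f_v\in X$, then $v\in W^\circ$, because $p(v)$ and $q(v)$ lie in $W$. By counting, $X=\{f_v:v\in W^\circ\}$. In particular,
\begin{equation}\label{eq:closed}
v\in W^\circ\quad\Longrightarrow\quad p(v),\,q(v)\in W .
\end{equation}

We show by induction along the arcs of $A$ that
\begin{itemize}
\item for every reachable $e^-$, both ends of $e$ lie in $W-\max W$;
\item for every reachable $e^+$, both ends of $e$ lie in $W-\min W$;
\item for every reachable $f_v$, we have $v\in W^\circ$.
\end{itemize}
This holds for $(ab)^-$ and $(bc)^+$. Suppose that it holds for $e^-$, and let $P$ and $z$ be as in the definition of $A$.

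Of two distinct vertices of $W-\max W$, the larger lies in $W^\circ$. By \eqref{eq:closed}, its parent in $T^-$ is again in $W-\max W$. Start from the two ends of $e$, and repeatedly replace the larger vertex by its parent until the two coincide. This visits exactly the vertices of $P$, and the replaced vertices are those of $P-z$. Hence $P-z\subseteq W^\circ$. All out-neighbors of $e^-$ are defined by vertices of $P-z$, so they have the required property. The case of $e^+$ is symmetric.

It follows that $y\in W^\circ$. Then $f_y\in X$, a contradiction.
\end{proof}

\begin{claim}\label{cl:complete}
The set $\{f_v:v\in Y\}+g$ is dependent.
\end{claim}
\begin{proof}
Consider the two forests on $V$ with edge sets $\{vp(v):v\in Y\}$ and $\{vq(v):v\in Y\}$. Call them the \emph{lower} and the \emph{upper} forest. Let $K^-$ and $K^+$ be their respective components containing $b$. Each of $K^-$ and $K^+$ has exactly one vertex outside $Y$, namely its root.

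By rule (i), the whole path of a reachable node $e^-$ lies in one component of the lower forest. Likewise, the path of a reachable node $e^+$ lies in one component of the upper forest.

Call a reachable node $e^-$ \emph{good} if both ends of $e$ are in $K^-$ and the larger end is in $K^+$. Call a reachable node $e^+$ \emph{good} if both ends of $e$ are in $K^+$ and the smaller end is in $K^-$. The nodes $(ab)^-$ and $(bc)^+$ are good.

Let $e^-$ be good, where $e=uw$ and $u<w$, and let $P$ and $z$ be as before. Then $P\subseteq K^-$. The graph $P-z$ consists of a subpath containing $w$ and, if $z\ne u$, a second subpath containing $u$. By rule (ii), each subpath lies within one component of the upper forest. If there are two subpaths, rule (iii) puts $u$ and $w$ in the same component. Since $w\in K^+$, we conclude that
\[
P-z\subseteq K^-\cap K^+ .
\]
So every node to which $e^-$ points by (ii) or (iii) is good, and every $f_v$ to which it points by (i) has $v\in K^-\cap K^+$. The case of a good node $e^+$ is symmetric. By induction, $Y\subseteq K^-\cap K^+$.

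Let $W=K^-\cup K^+$, so that $|W|\le|Y|+2$. The set $W$ contains $a$, $b$ and $c$. It also contains $v$, $p(v)$ and $q(v)$ for every $v\in Y$. We have thus found $|Y|+1$ faces on at most $|Y|+2$ vertices, which violates \eqref{eq:count}.
\end{proof}

By Claim~\ref{cl:sound}, every reachable heavy face is the head of an exchange arc from $g$. If a heavy face $f$ is not reachable, then $B+g-f$ contains the dependent set of Claim~\ref{cl:complete}, so there is no such arc.
\end{proof}

\subsection{Data structure}

The graph $A$ can still have quadratically many arcs, but they now come in groups that correspond to tree paths.

\begin{lemma}\label{lem:dijkstra}
Given a certificate $\pi$ and a face $g$, we can compute in $O(n\log n)$ time the reduced distances from $g$ in $R$. In the same time we can compute a shortest path from $g$ to a given reachable face that has the fewest arcs among all such shortest paths.
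\end{lemma}
\begin{proof}
We describe the construction for $T^-$. The tree $T^+$ is treated in the same way.

Choose an integer $\rho$ such that, for every $j\le\log_2 n$, at most $n/2^j$ vertices have depth congruent to $\rho$ modulo $2^j$. To do so, choose the bits of $\rho$ from the lowest upward, each time keeping the smaller of the two residue classes. For every $j$ and every such vertex $v$ of depth at least $2^j$, define the \emph{block} $(v,j)$ to consist of $v$ and its $2^j-1$ nearest proper ancestors. There are at most $2n$ blocks. A block with $j\ge1$ is the union of two blocks of half its size.

Consider a path that runs toward the root and does not contain it. Its depths form an interval, which splits into $O(\log n)$ dyadic intervals shifted by $\rho$. The path is therefore a union of $O(\log n)$ blocks. If each block stores the parent of its top vertex, we can list these blocks in $O(\log n)$ time.

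Create two nodes for each block, one for rule (i) and one for rule (ii). The nodes of a block with $j\ge1$ point to the corresponding nodes of its two halves. The two nodes of a block $(v,0)$ point to $f_v$ and to $(v\,p(v))^+$, respectively. We omit the latter arc if its head does not exist.

For each node $e^-$, find the apex by a nearest common ancestor query~\cite{HT}. The vertices in rule (i) form at most two paths running toward the root, and so do the vertices in rule (ii). Replace the arcs given by these two rules with arcs to the $O(\log n)$ block nodes that cover the paths. This does not change reachability among the nodes of $A$.

Give all arcs length zero, and then add the flip arcs. The resulting graph $H$ has $O(n)$ nodes and $O(n\log n)$ arcs. Call its nodes other than faces \emph{helpers}. By Proposition~\ref{prop:exchange}, there is a path from one face to another through one or more helpers, and through no other face, exactly when $R$ has the corresponding exchange arc.

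For a helper $h$, let $\pi(h)$ be the maximum of $\pi(f)$ over the heavy faces $f$ that $h$ reaches through helpers only. Delete $h$ if there is no such face. To compute these values, search backward from the heavy faces in decreasing order of $\pi$, visiting each helper once.

All reduced lengths in $H$ are now nonnegative. For an arc leaving a helper, this follows from the definition. For an arc from a light face to a helper, it holds because $\pi$ is a certificate. Run Dijkstra's algorithm on $H$ with a Fibonacci heap~\cite{FT}, breaking ties in length by the number of arcs that leave a face. This number is the number of arcs of the corresponding path in $R$. The total time is $O(n\log n)$.
\end{proof}

\subsection{Using the data structure to update one edge}

\begin{lemma}\label{lem:update}
Suppose that we have a certificate for $(O,\Phi)$, and let $e\in\Phi$. Each of the following operations takes $O(n\log n)$ time.
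\begin{itemize}
\item \textsc{Release}$(e)$ returns an acyclic orientation $O'$ that agrees with $O$ on $\Phi-e$, together with a certificate for $(O',\Phi-e)$.
\item \textsc{Reverse}$(e)$ returns an acyclic orientation $O'$ that agrees with $O$ on $\Phi-e$ and differs from it on $e$, together with a certificate for $(O',\Phi)$. It requires that some such acyclic orientation exists.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\pi$ be the certificate. Let $e$ be assigned to $f$, and let $g$ be its other face. If $e$ were free, it would give a flip arc $f\to g$ of reduced length
\[
\delta=c(e,g)-c(e,f)+\pi(f)-\pi(g).
\]
If $\delta\ge0$, then \textsc{Release} has nothing to do. In all other cases, we compute the reduced distances $d$ from $g$ in $R$ by Lemma~\ref{lem:dijkstra}.

For \textsc{Reverse}, we first check that $d(f)$ is finite. Let $O^*$ be an orientation as required, with set $B^*$ of heavy faces. Take the flip arcs of all edges on which $O$ and $O^*$ differ, including the arc $f\to g$ of $e$. At each face, in-degree minus out-degree equals the change in load. By (M3), there are exchange arcs that match $B^*\setminus B$ to $B\setminus B^*$. Adding them makes every in-degree equal to the out-degree. Hence the arc of $e$ lies on a directed cycle, and the rest of that cycle is a $g$--$f$ path in $R$.

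Let $\theta=d(f)$ for \textsc{Reverse}, and let $\theta=\min\{d(f),-\delta\}$ for \textsc{Release}. Define
\[
\pi'(x)=\pi(x)+\min\{d(x),\theta\}\qquad(x\in F).
\]
By the triangle inequality, $\pi'$ is also a certificate for $(O,\Phi)$. Under $\pi'$, the arc of $e$ has reduced length $\delta+\theta$. If the operation is \textsc{Release} and $\theta=-\delta$, we return $O$ and $\pi'$.

Otherwise $\theta=d(f)$. Let $P$ be a shortest $g$--$f$ path in $R$ with the fewest arcs. All its arcs have reduced length zero under $\pi'$. Obtain $O'$ by reversing $e$ and every edge whose flip arc is on $P$. We return $O'$ and $\pi'$. It remains to verify them.

Let $g_1\to f_1,\dots,g_k\to f_k$ be the exchange arcs of $P$, in order. No two of them are consecutive, since each goes from a light face to a heavy one. The reversals therefore raise the load of each $g_i$ to $2$, lower the load of each $f_i$ to $1$, and change no other load. The new set of heavy faces is
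\[
B'=(B\setminus\{f_1,\dots,f_k\})\cup\{g_1,\dots,g_k\},
\]
and $\pi'(g_i)=\pi'(f_i)$ for all $i$.

Sort the indices increasingly by the key $(\pi'(g_i),i)$. Suppose that $g_i\to f_j$ is an exchange arc and that $j$ comes after $i$ in this order. Then
\[
\pi'(g_i)\ge\pi'(f_j)=\pi'(g_j)\ge\pi'(g_i).
\]
So equality holds, and $j>i$. The arc then has reduced length zero and is a shortcut of $P$, contrary to the choice of $P$. Thus (M4) applies and $B'$ is a base. By Lemma~\ref{lem:acyclic}, $O'$ is acyclic.

The base $B$ has minimum $\pi'$-weight, and $\pi'(B')=\pi'(B)$. Hence $B'$ has minimum weight too, and all exchange arcs of $O'$ have nonnegative reduced length. The flip arcs of the edges reversed along $P$ have reduced length zero, and the other flip arcs of $R$ are unchanged. Finally, in \textsc{Release}, the new flip arc of $e$ has reduced length $-(\delta+\theta)>0$.
\end{proof}

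\section{Divide-and-conquer algorithm}\label{sec:dc}

In this section we prove Theorem~\ref{thm:orient}.

\subsection*{Overview}

Start with any acyclic orientation, with all edges fixed and $\pi=0$, and release the edges one by one. By Lemmas~\ref{lem:cert} and~\ref{lem:update}, this already solves the problem in $O(n^2\log n)$ time. To do better, we release only the edges of a separating cycle.

Let $C=v_1v_2\dots v_k$ be a cycle of $G$. Its \emph{ordered orientation} consists of the directed path $v_1\to v_2\to\dots\to v_k$ and the arc $v_1\to v_k$. This orientation determines the relative order of all vertices of $C$, so a choice made on one side of $C$ cannot conflict with a choice made on the other. In the residual graph, it allows arcs between the two sides in one direction only. This is what lets us combine two certificates.

\subsection{The algorithm}

Let $F_1$ be the set of faces to the right of $C$, traversed as $v_1v_2\dots v_kv_1$, and let $F_2=F\setminus F_1$. For $i=1,2$, let $G_i$ consist of the closed disk formed by $F_i$, together with a new vertex on the other side of $C$ that is joined to all vertices of $C$. Both directions of each new edge cost zero. Then $G_i$ is a triangulation. Its faces are those of $F_i$ and $k$ new faces.

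\medskip\noindent\textbf{Algorithm} \textsc{Orient}$(G)$. It returns an acyclic orientation $O$ and a certificate for $(O,\emptyset)$.
\begin{enumerate}
\item If $n$ is below a suitable constant, use the $O(n^2\log n)$-time method above and return.
\item Find a cycle $C$ by Theorem~\ref{thm:miller}, and construct $G_1$ and $G_2$.
\item Call \textsc{Orient}$(G_1)$ and \textsc{Orient}$(G_2)$.
\item In each $G_i$, go through the edges of $C$. Fix the edge, and apply \textsc{Reverse} to it if it disagrees with the ordered orientation. Let $O_i$ and $\pi_i$ be the resulting orientation and certificate.
\item Let $O$ be the union of $O_1$ and $O_2$, restricted to $G$. Let $\pi=\pi_1$ on $F_1$ and $\pi=\pi_2+M$ on $F_2$, where $M=\max\pi_1-\min\pi_2$. Fix the edges of $C$ in $G$.
\item Apply \textsc{Release} to each edge of $C$, and return the result.
\end{enumerate}

Step~4 is valid for two reasons. Fixing an edge only removes an arc from the residual graph, so it preserves the certificate. Also, the ordered orientation is acyclic, so it extends to an acyclic orientation of $G_i$. The requirement of \textsc{Reverse} is therefore always met.

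\begin{lemma}\label{lem:glue}
After Step~5, $O$ is acyclic and $\pi$ is a certificate for $(O,E(C))$.
\end{lemma}
\begin{proof}
Both $O_1$ and $O_2$ are acyclic and contain the path $v_1\to\dots\to v_k$. Hence a directed path from $v_a$ to $v_b$ within one closed side of $C$, with at least one edge, has $a<b$. A directed cycle of $O$ cannot lie within one side. So it would be a concatenation of such paths, which is impossible. Thus $O$ is acyclic.

A free edge has both its faces in the same set $F_i$. Its flip arc has the same reduced length as in $G_i$, which is nonnegative.

Now let $g\to f$ be an exchange arc. Let $B$, $B_1$ and $B_2$ be the sets of heavy faces of $O$, $O_1$ and $O_2$. A face of $F_i$ has the same load in $O$ as in $O_i$. Put $n'=|V(F_1)|$. Exactly one edge of $C$, namely $v_1v_k$, is assigned to a face outside $F_1$. By Observation~\ref{obs:disk},
\begin{equation}\label{eq:tight}
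|B\cap F_1|=n'-2 .
\end{equation}
We consider three cases.

\textbf{Case 1: $g\in F_1$.} By \eqref{eq:tight}, the set $(B\cap F_1)+g$ is dependent, so it contains a circuit. Independence of a subset of $F_1$ means the same in $G$ as in $G_1$. By (M2), this circuit is therefore the unique circuit of both $B+g$ and $B_1+g$. It follows that $f\in F_1$, and that $g\to f$ is an exchange arc of $O_1$. Hence $\pi(g)\ge\pi(f)$.

\textbf{Case 2: $g\in F_2$ and $f\in F_1$.} Here $\pi(g)\ge\pi(f)$ by the choice of $M$.

\textbf{Case 3: $g,f\in F_2$.} It suffices to show that $g\to f$ is an exchange arc of $O_2$. Suppose that it is not. Then some nonempty set $X\subseteq B_2+g-f$ satisfies $|X|\ge|V(X)|-1$. Write $X=X'\cup X''$, where $X'\subseteq F_2$ and $X''$ consists of new faces of $G_2$. The set $X''$ is nonempty, since otherwise $X$ would be a dependent subset of $B+g-f$.

Since $X''\subseteq B_2$, we have $|V(X'')|\ge|X''|+2$. Let $h=|V(X')\setminus V(C)|$. None of these $h$ vertices is in $V(X'')$. Therefore
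\[
|X'|=|X|-|X''|\ge\bigl(|V(X'')|+h-1\bigr)-|X''|\ge h+1 .
\]
By \eqref{eq:tight}, the set $X'\cup(B\cap F_1)$ has at least $n'+h-1$ faces, and they have at most $n'+h$ vertices in total. This is a dependent subset of $B+g-f$, a contradiction.
\end{proof}

By Lemmas~\ref{lem:update} and~\ref{lem:glue} and induction, \textsc{Orient} returns an acyclic orientation with a certificate in which no edge is fixed. By Lemma~\ref{lem:cert}, this orientation is optimal.

\subsection{Running time}

Let $n_i$ be the number of vertices of $G_i$. The cycle $C$ has at most $\sqrt{8n}$ vertices, so
\[
n_i\le \tfrac23n+\sqrt{8n}+1\qquad\text{and}\qquad n_1+n_2\le n+\sqrt{8n}+2 .
\]
Steps 4 and 6 perform at most $3|C|$ updates. The other nonrecursive work is linear. The running time thus satisfies
\[
T(n)\le T(n_1)+T(n_2)+O(n^{3/2}\log n).
\]
Choose the constant in Step~1 so that, above it, $n_i\le0.7n$ and $\sqrt{0.7}\,(n_1+n_2)\le 0.9n$. Then $n_1^{3/2}+n_2^{3/2}\le0.9\,n^{3/2}$, and induction gives $T(n)=O(n^{3/2}\log n)$. This proves Theorem~\ref{thm:orient}, and hence Theorem~\ref{thm:main}.

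The algorithm only adds, subtracts and compares costs, and the numbers can be kept small. Let $L$ be the sum of the absolute values of all costs. Before each update, replace the certificate by the distances in $R$ from a new source that has an arc of length zero to every face. This takes one more run of Dijkstra's algorithm on $H$, using the old certificate. The distances form a certificate with values in $[-L,0]$. All potentials and distances in the algorithm are then $O(L)$ in absolute value.

\section{Extension to dijoins and strong orientations}\label{sec:ext}

\begin{corollary}
For inputs with $m$ edges, where parallel edges are allowed, the following can be found in $O(m^{3/2}\log m)$ time:
\begin{enumerate}
\item[(a)] a minimum-weight dijoin of a weakly connected planar digraph with nonnegative weights;
\item[(b)] a minimum-cost strongly connected orientation of a $2$-edge-connected planar graph, given a real cost for each direction of each edge.
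\end{enumerate}
\end{corollary}
\begin{proof}
The planar dual has $O(m)$ vertices. The minimal directed cuts of a connected plane digraph correspond to the directed cycles of its dual.

For (a), it follows that the dijoins are the feedback arc sets of the dual, and we apply Theorem~\ref{thm:main}.

For (b), an orientation is strongly connected if and only if its dual is acyclic. The dual has no loops, because the input has no bridges. Parallel edges of the dual point the same way in every acyclic orientation, so we merge them and add their costs. We then triangulate with edges of cost zero. Every acyclic orientation extends to the added edges, so Theorem~\ref{thm:orient} applies.
\end{proof}

The solution can also be maintained when the weights change. To change the weight of one arc of $D$, fix the corresponding edge of $G$, change its cost, and release it. This gives a new minimum-weight feedback arc set in $O(n\log n)$ time.

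\begin{thebibliography}{99}\setlength{\itemsep}{0pt}

\bibitem{BDLM} P.~Bertolazzi, G.~Di Battista, G.~Liotta and C.~Mannino. Upward drawings of triconnected digraphs. \emph{Algorithmica} 12, 1994.

\bibitem{CS} K.~Chandrasekaran and H.~Sagar. Canonical cut hierarchy in almost-linear time via reduction to max-flow. arXiv:2611.08466, 2026.

\bibitem{CR} J.~Cheriyan and J.~H. Reif. Directed $s$-$t$ numberings, rubber bands, and testing digraph $k$-vertex connectivity. \emph{Combinatorica} 14, 1994.

\bibitem{Packing} Exact (min-cost) arborescence packing and tree packing in almost-linear time. Preprint, arXiv:2612.22926, 2026.

\bibitem{FLN} J.~Fakcharoenphol, B.~Laekhanukit and D.~Nanongkai. Faster algorithms for semi-matching problems. ICALP 2010; arXiv:1004.3363.

\bibitem{FLSW} H.~Fleischmann, J.~Li, T.~Saranurak and B.~Wang. Directed global minimum cut in almost-linear time. arXiv:2610.10898, 2026.

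\bibitem{FrankDijoin} A.~Frank. How to make a digraph strongly connected. \emph{Combinatorica} 1, 1981.

\bibitem{FrankMI} A.~Frank. A weighted matroid intersection algorithm. \emph{Journal of Algorithms} 2, 1981.

\bibitem{FrankTardos} A.~Frank and \'E.~Tardos. Matroids from crossing families. In \emph{Finite and Infinite Sets}, North-Holland, 1984.

\bibitem{FOR} H.~de Fraysseix, P.~Ossona de Mendez and P.~Rosenstiehl. Bipolar orientations revisited. \emph{Discrete Applied Mathematics} 56, 1995.

\bibitem{FT} M.~L. Fredman and R.~E. Tarjan. Fibonacci heaps and their uses in improved network optimization algorithms. \emph{Journal of the ACM} 34, 1987.

\bibitem{Gabow93} H.~N. Gabow. A framework for cost-scaling algorithms for submodular flow problems. FOCS 1993.

\bibitem{Gabow95} H.~N. Gabow. Centroids, representations, and submodular flows. \emph{Journal of Algorithms} 18, 1995.

\bibitem{GS} H.~N. Gabow and M.~Stallmann. Efficient algorithms for graphic matroid intersection and parity. ICALP 1985.

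\bibitem{GT} L.~Georgiadis and R.~E. Tarjan. Dominator tree certification and divergent spanning trees. \emph{ACM Transactions on Algorithms} 12, 2016.

\bibitem{HT} D.~Harel and R.~E. Tarjan. Fast algorithms for finding nearest common ancestors. \emph{SIAM Journal on Computing} 13, 1984.

\bibitem{Karp} R.~M. Karp. Reducibility among combinatorial problems. In \emph{Complexity of Computer Computations}, 1972.

\bibitem{Karzanov} A.~V. Karzanov. On the minimal number of arcs of a digraph meeting all its directed cutsets. \emph{Graph Theory Newsletters} 8, 1979.

\bibitem{LT} R.~J. Lipton and R.~E. Tarjan. Applications of a planar separator theorem. \emph{SIAM Journal on Computing} 9, 1980.

\bibitem{Lucchesi} C.~L. Lucchesi. \emph{A Minimax Equality for Directed Graphs}. PhD thesis, University of Waterloo, 1976.

\bibitem{LY} C.~L. Lucchesi and D.~H. Younger. A minimax theorem for directed graphs. \emph{Journal of the London Mathematical Society} 17, 1978.

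\bibitem{Miller} G.~L. Miller. Finding small simple cycle separators for 2-connected planar graphs. \emph{Journal of Computer and System Sciences} 32, 1986.

\bibitem{Oxley} J.~Oxley. \emph{Matroid Theory}, second edition. Oxford University Press, 2011.

\bibitem{Schrijver} A.~Schrijver. \emph{Combinatorial Optimization: Polyhedra and Efficiency}. Springer, 2003.

\bibitem{SV} F.~B. Shepherd and A.~Vetta. Visualizing, finding and packing dijoins. In \emph{Graph Theory and Combinatorial Optimization}, Springer, 2005.

\bibitem{Whiteley} W.~Whiteley. A matroid on hypergraphs, with applications in scene analysis and geometry. \emph{Discrete \& Computational Geometry} 4, 1989.

\bibitem{Zhou} Z.~Zhou. Minimum-cost $k$-arborescence packing in $\tilde O(km+k^4n)$ time. arXiv:2611.08256, 2026.

\end{thebibliography}

\appendix
\section{Quoted results}\label{app}

\paragraph{Matroids}
For (M1), see \cite[Section~11.1]{Oxley}. For the other facts, see \cite[Chapter~39]{Schrijver}.
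\begin{enumerate}
\item[(M1)] Let $\varphi$ be an integer-valued, nondecreasing, submodular set function. The sets $I$ such that $|X|\le\varphi(X)$ for all nonempty $X\subseteq I$ are the independent sets of a matroid.

\item[(M2)] If $B$ is a base and $g\notin B$, then $B+g$ contains a unique circuit. For $f\in B$, the set $B+g-f$ is a base if and only if $f$ belongs to this circuit.

\item[(M3)] For any two bases $B$ and $B'$, there is a bijection $\sigma:B'\setminus B\to B\setminus B'$ such that $B+g-\sigma(g)$ is a base for every $g\in B'\setminus B$. Consequently, a base has minimum weight if and only if no single exchange lowers its weight.

\item[(M4)] Let $B$ be a base, and let $g_1,\dots,g_k\notin B$ and $f_1,\dots,f_k\in B$ be distinct. Suppose that each $B+g_i-f_i$ is a base, and that $B+g_i-f_j$ is not a base whenever $j>i$. Then $(B\setminus\{f_1,\dots,f_k\})\cup\{g_1,\dots,g_k\}$ is a base.
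\end{enumerate}

\paragraph{Low-high orders}
Georgiadis and Tarjan construct a low-high order of the dominator tree of any rooted digraph in linear time. We need only the case in which every vertex is a child of the root in that tree. Such orders are closely related to the directed $s$-$t$ numberings of Cheriyan and Reif~\cite{CR}.

\begin{theorem}[\cite{GT}]\label{thm:lowhigh}
Consider a digraph with a root $r$ that has no entering arcs. Suppose that every vertex is reachable from $r$, and that this remains true after deleting any one vertex other than $r$. Then one can compute in linear time a linear order of the vertices such that every $v\ne r$ has an arc from $r$, or has in-neighbors $u$ and $w$ with $u<v<w$.
\end{theorem}

\paragraph{Cycle separators}
We use Miller's theorem for triangulations with unit vertex weights.

\begin{theorem}[\cite{Miller}]\label{thm:miller}
In a triangulation with $n$ vertices, one can find in $O(n)$ time a simple cycle with at most $\sqrt{8n}$ vertices such that at most $2n/3$ vertices lie strictly on each side of it.
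\end{theorem}

\end{document}
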